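\documentclass{amsart}
\usepackage{amssymb,amsmath}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cM{\mathcal M}\def\wtM{\widetilde M}\def\whM{\widehat M}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\title{Uniqueness and non-uniqueness of helicoids with handles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\em Abstract: Up to similarity, exactly one properly embedded minimal surface of genus one in $\R^3$ has one end and contains a straight line. This was conjectured by Hoffman, Weber and Wolf. In genus three there are at least two such surfaces.}

\section{Introduction}
A {\em genus-$\gamma$ helicoid} is a nonflat, properly embedded minimal surface in $\R^3$ with genus $\gamma$ and one end. Let $X$, $Y$, $Z$ be the coordinate axes. We prove two theorems.

\begin{theorem}\label{T1}
Up to similarity, there is only one genus-one helicoid that contains a straight line.
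\end{theorem}

\begin{theorem}\label{T2}
There is a genus-three helicoid that contains $X\cup Z$ and meets $Y$ in exactly three points.
\end{theorem}

Hoffman, Traizet and White \cite{HTW} constructed, for every $\gamma$, a genus-$\gamma$ helicoid that contains $X\cup Z$ and meets $Y$ in $2\gamma+1$ points. The surface of Theorem \ref{T2} is not similar to theirs (see Section \ref{sym}). So the conjecture of Meeks and Rosenberg \cite{MR05} that there is one helicoid of each genus fails already in genus three, even among surfaces with the largest possible symmetry group. The new surface is a limit of the following periodic ones.

\begin{theorem}\label{T3}
For every $\alpha>\pi$ there is a properly embedded minimal surface that contains $X\cup Z$, meets $Y$ in three points, and is invariant under a screw motion of angle $2\alpha$, with a quotient of genus three and two helicoidal ends.
\end{theorem}

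We do not decide whether every genus-one helicoid contains a line, nor whether uniqueness holds in genus two.

\subsection{Earlier work}
Hoffman, Karcher and Wei \cite{HKW} found an immersed genus-one helicoid. Embedded ones were constructed by three different methods in \cite{WHW}, \cite{HW08} and \cite{HTW}. By Theorem \ref{T1}, these three constructions give the same surface. The theorem is the conjecture of Hoffman, Weber and Wolf recorded in the introduction of \cite{BB}. Its analogue for translation-invariant surfaces, whose Weierstrass data are algebraic, is due to Ferrer and Mart\'{\i}n \cite{FM}. Baker--Akhiezer functions, of which the Lam\'e function in Section \ref{S3} is the simplest, were brought to this problem by Bobenko \cite{Bo}. For bilinear relations on minimal surfaces see P\'erez \cite{P}.

The idea of letting the angle of a screw motion tend to infinity comes from \cite{WHW}, and that of counting surfaces mod $2$ from \cite{HW08,HTW}. Degenerations into parallel helicoidal columns were studied by Traizet and Weber \cite{TW} and by Freese \cite{F}, who conjectured that uniqueness fails in genus two. Section \ref{open} is modelled on their constructions, but our middle column has handles.

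\section{Preliminaries}
\subsection{Weierstrass data}
Write points of $\R^3$ as $(x,z)$ with $x=x_1+ix_2$. An oriented minimal surface carries a holomorphic form $dw=ds+i\,dz$ and a meromorphic function $g=e^f$, $f=u+iv$, such that
\begin{equation}\label{weier}
dx=\tfrac12\big(g\,dw+\overline{g^{-1}dw}\big).
\end{equation}
The unit normal is $N=(-ie^{iv}/\cosh u,\tanh u)$. Along a level curve of $z$ we have $dx=e^{iv}\cosh u\,ds$, so $v$ is the direction of the tangent. The zeros of $dw$ are the {\em vertical points}. There $g$ has a zero or a pole of the same order. Put
$$y=df/dw.$$
The principal curvatures are $\pm|y|/\cosh^2u$. The right-handed helicoid $H$ is given by $f=w$. We use the following results.

\begin{enumerate}
\item[(K1)] A genus-$\gamma$ helicoid is conformally a once-punctured compact surface. After a similarity it is asymptotic to $H$, $dw$ has a double pole at the puncture, and $df-dw$ is holomorphic there \cite{MR05,BB}.
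\item[(K2)] If a properly embedded minimal surface of finite genus has more than one end, each annular end is asymptotic to a plane or a catenoid. The surface has either finite topology and at least two catenoidal ends, or infinitely many annular ends \cite{C,CKMR,HM}.
\item[(K3)] Complete embedded minimal surfaces with uniformly bounded curvature that meet a fixed ball subconverge smoothly. The limit is a union of parallel planes, or a connected, nonflat, properly embedded surface with multiplicity one \cite{MR05}.
\item[(K4)] Suppose a nonflat, properly embedded minimal surface has finite total curvature modulo a translation. Then the ends of the quotient are all asymptotic to parallel planes, all to helicoids, or all to flat annuli parallel to the translation \cite{MR93}.
\end{enumerate}

\subsection{Symmetries}\label{sym}
Let $G=\{1,\rho_X,\rho_Y,\rho_Z\}$ be the group of half-turns about the axes. A symmetry of a genus-$\gamma$ helicoid, $\gamma\ge1$, preserves $H$ and the finite set of vertical points. So the symmetry group is conjugate to a subgroup of $G$. Of the three half-turns only $\rho_Y$ preserves the orientation of the surface. If the surface contains $X\cup Z$, we call it {\em symmetric}. It is then $G$-invariant and meets $Y$ orthogonally in the fixed points of $\rho_Y$, the {\em $Y$-points}. Their number is an invariant of similarity.

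If a genus-one helicoid contains a line, it has a symmetry that reverses its orientation. By \cite{BBs} it also has a nontrivial one that preserves it. So its group is $G$. The involutions $\rho_X$ and $\rho_Z$ are anticonformal and fix the puncture, so each fixes a curve. Hence the surface is symmetric.

\subsection{Setup}
Let $\alpha\neq0$. A {\em piece of angle $\alpha$} is a connected, properly embedded minimal surface $M$ of finite genus $\gamma$ in the slab $|z|\le|\alpha|$ such that
\begin{itemize}
\item $M$ contains $X$ and the part of $Z$ in the slab,
\item $\partial M$ consists of one line in each boundary plane,
\item $M$ has two ends, each mapped by $w$ onto a half-strip, and $y\to\operatorname{sign}\alpha$ there.
\end{itemize}
The ends are asymptotic to $H$ or to its mirror image, and the boundary lines have directions $e^{\pm i\alpha}$. Schwarz reflection extends $M$ to a complete embedded surface $\wtM$. Gluing the two boundary lines by $\rho_X$ gives the quotient $\whM$ of $\wtM$ by a screw motion. On $\whM$, the form $dw$ has two simple poles and $2\gamma$ zeros, and $y$ has degree at most $4\gamma$. The total curvature of $M$ is $4\pi\gamma+4|\alpha|$. Moreover:
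\begin{enumerate}
\item[(K5)] A piece with $|\alpha|\le\pi/2$ is part of a helicoid \cite[Theorem 3.4]{HW09}. So is a piece of genus $0$, since $y$ is then constant.
\end{enumerate}

For a piece or a symmetric genus-$\gamma$ helicoid, let $\tau\in\frac\pi2+\pi\Z$ be the angle through which the normal turns along the positive ray $X^+$. The sign is chosen so that $\tau(H)=\pi/2$. A mirror reflection reverses both $\alpha$ and $\tau$. Define
\begin{align*}
\cM_1&=\{\text{pieces of genus $1$ with $\alpha>0$}\},\\
\cM_3&=\{\text{pieces of genus $3$ with $\alpha>0$, three $Y$-points and $\tau=3\pi/2$}\}.
\end{align*}
A piece of genus one also has three $Y$-points, because $\rho_Y$ has four fixed points on the torus $\whM$ and one of them comes from $\partial M$. By the Euler characteristic, $M/G$ is a disk for $M\in\cM_1$ and a M\"obius band for $M\in\cM_3$.

\subsection{The ideas behind the proofs}
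In genus one there is a curve of candidate Weierstrass data, with one period left to close. Together, that period and a flux form a vector in the plane. A bilinear relation and the heat equation show that this vector rotates monotonically along the curve. Sturm comparison shows that it rotates by at most $\pi$.

In genus three, take a left-handed, translation-invariant genus-one helicoid and place two right-handed helicoids far away on either side of it. From a distance this looks like one right-handed helicoid. We show that this configuration, at $\alpha=\pi$, is the only degeneration in $\cM_3$, and that it gives birth to an odd number of surfaces. These must persist as $\alpha\to\infty$, and the value of $\tau$ prevents the limit from having genus one.

\subsection{Organization of the paper}
Section \ref{S3} treats genus one and Section \ref{S4} genus three. Each states a few propositions, derives the theorems from them, and then proves them. The geometric lemmas are collected in the Appendix, which does not depend on those two sections.

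\section{Genus one}\label{S3}
For $\omega>0$ let $\wp,\zeta,\sigma$ be the Weierstrass functions of the rhombic lattice generated by $i\pi$ and $\omega+i\pi/2$. Its real period is $2\omega$. Put $e=\wp(\omega)$ and
$$\sigma_1(t)=\exp(-\zeta(\omega)t)\frac{\sigma(\omega+t)}{\sigma(\omega)},\qquad \zeta_1=\frac{\sigma_1'}{\sigma_1},\qquad \wp_1(t)=-\zeta_1'(t)=\wp(\omega+t).$$
The function $\sigma_1$ is even, and $\wp_1$ increases from $e$ to $\infty$ on $[0,\omega)$. Let $E$ be the mean of $\wp$ over the imaginary period. By Legendre's relation, its mean over the real period is $E-2/\omega$. Let
$$h(t)=\zeta_1(t)+Et.$$
If $E>e$, define $p\in(0,\omega)$ by $\wp_1(p)=E$. It is the maximum point of $h$ on $(0,\omega)$. The function
$$\psi(t,\nu)=\left(\frac{\sigma_1(\nu+t/2)}{\sigma(\nu)\,\sigma_1(t/2)}\right)^2\exp(-t\zeta(\nu))$$
is doubly periodic in $\nu$. Let $I_Z(t)$ and $I_X(t)$ be its means over the imaginary and the real period. They are real for real $t$. Put
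$$\mathbf I(\omega)=\big(I_Z(2p),\ \omega I_X(2p)\big)\in\R^2.$$

\begin{proposition}\label{P1}
A symmetric genus-one helicoid is determined up to similarity by a number $\omega$ for which $E>e$ and $I_X(2p)=0$.
\end{proposition}

\begin{proposition}\label{P2}
The set where $E>e$ is an interval $(\omega_0,\infty)$ with $\omega_0>0$. On it, $p<\omega/2$ and $\frac d{d\omega}\big(p\,h(p)\big)>0$.
\end{proposition}

\begin{proposition}\label{P3}
The vector $\mathbf I$ never vanishes, and its argument is strictly monotone.
\end{proposition}

\begin{proposition}\label{P4}
The vector $\mathbf I$ never has the direction $(0,-1)$. Its first coordinate is positive near both ends of $(\omega_0,\infty)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
The argument of $\mathbf I$ can be taken in $(-\pi/2,3\pi/2)$. It is monotone and lies in $(-\pi/2,\pi/2)$ near both ends, hence everywhere. So $I_X(2p)$ vanishes at most once. Existence is known \cite{WHW}.
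\end{proof}

\subsection{Proof of Proposition \ref{P1}}
We use the theta functions $\vartheta(\nu)=\sigma(\nu)\exp(E\nu^2/2)$ and $\vartheta_1(t)=\sigma_1(t)\exp(Et^2/2)$. Up to factors that depend only on $\omega$,
\begin{equation}\label{theta}
\begin{split}
\vartheta(\nu)&=\sum_{n\ge0}\pm e^{-\omega(2n+1)^2/4}\sinh(2n+1)\nu,\\
\vartheta_1(t)&=e^{-2t}\vartheta(\omega+t)=\sum_{n\ge0}\pm e^{-\omega(2n+1)^2/4}\cosh(2n+1)t .
\end{split}
\end{equation}
Also $\vartheta(\nu+\omega+i\pi/2)$ is a constant multiple of $e^{2\nu}\vartheta(\nu)$, and $h=\vartheta_1'/\vartheta_1$.

Normalize the surface as in (K1). The fixed set of $\rho_X$ is connected, so the torus is rhombic. Choose a coordinate $\nu$ with the lattice above, so that the end is $\nu=0$ and $X$, $Z$ are the real and imaginary axes. The origin of $\R^3$ is $\nu=\omega$. The form $dw$ is real along $X$ and has real periods. So, changing the sign of $\nu$ if necessary,
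$$dw=-c(\wp-E)\,d\nu,\qquad w=c\,\vartheta'/\vartheta,\qquad c>0.$$
By Lemma \ref{L1}, the pole of $g$ lies in $(0,\omega)$. Hence $E>e$, the pole is $\omega-p$, and
$$g=C\,e^{w+2j\nu}\,\frac{\vartheta(\nu+\omega-p)}{\vartheta(\nu-\omega+p)},\qquad j\in\Z.$$
Periodicity under $\omega+i\pi/2$ gives $c=2p-(j+2)\omega$. Going up $Z$, the function $v-z$ changes by $2\pi(j+1)$, so $j=-2$ by Lemma \ref{L1}. Using the symmetries to fix $C$, we get
$$c=2p,\qquad g=\pm e^w\,\frac{\vartheta_1(\nu-p)}{\vartheta_1(\nu+p)}.$$
The sign corresponds to $\rho_Z$, and we take it to be $+$. Thus $\omega$ determines the surface. The identity
$\wp(\nu)-\wp_1(p)=\sigma_1(\nu-p)\sigma_1(\nu+p)/(\sigma(\nu)\sigma_1(p))^2$
gives
$$g^{-1}dw=-2p\,\psi(2p,\nu)\,d\nu .$$
The substitution $\nu\mapsto-\nu$ shows that $g\,dw$ has the same periods as $g^{-1}dw$. They are
\begin{equation}\label{AB}
A=-2\pi i\,p\,I_Z(2p),\qquad B=-4p\,\omega I_X(2p).
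\end{equation}
By \eqref{weier}, the period of $dx$ on the real cycle is $B$, so $B=0$.\qed

\subsection{Proof of Proposition \ref{P2}}
The last series in \eqref{theta} solves a heat equation. Therefore
\begin{equation}\label{burgers}
4\,\partial_\omega h=-h''-2hh'.
\end{equation}
We have $h'(0)=E-e$. Where this vanishes, \eqref{burgers} gives $4\partial_\omega h'(0)=\wp''(\omega)>0$, so it vanishes at most once. As $\omega\to\infty$, \eqref{theta} shows that $h-\tanh\to0$ uniformly on $[0,\omega/2]$, with derivatives. So $E-e$ and $E-2/\omega-e$ tend to $1$. Rotating the lattice by a right angle exchanges the two means and changes the sign of $\wp$. Hence $E<e$ for small $\omega$. This proves the first claim.

The product $(\wp(\nu)-e)(\wp(\omega-\nu)-e)$ is constant, so $|\wp-e|$ is constant on the line $\operatorname{Re}\nu=\omega/2$. Taking the mean on that line gives $E<\wp(\omega/2)=\wp_1(\omega/2)$. Thus $p<\omega/2$.

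Since $h'(p)=0$, equation \eqref{burgers} gives $\frac d{d\omega}h(p)=\wp_1'(p)/4>0$. As $h(p)\to1$, we get $0<h(p)<1$. Now differentiate $h'(p)=0$ and use the duplication formula $\wp''(a)/\wp'(a)=2\zeta(2a)-4\zeta(a)$ at $a=\omega+p$:
$$\frac{dp}{d\omega}=\frac14\frac{\wp_1''(p)}{\wp_1'(p)}+\frac{h(p)}2=1-\frac{h(\omega-2p)+h(p)}2\ge1-h(p)>0.\qquad\Box$$

\subsection{Proof of Proposition \ref{P3}}
The formulas for $w$ and $g$ make sense for all $\omega>\omega_0$. Near the puncture,
$$f=w+\frac{c_1}w+O(w^{-3}),\qquad c_1=-4p\,h(p).$$
Identify nearby tori by diffeomorphisms that preserve the coordinate $1/w$ near the puncture, and let a dot denote $d/d\omega$. Then
$$(g\,dw)^{\displaystyle\cdot}\wedge g^{-1}dw=(dw)^{\displaystyle\cdot}\wedge dw .$$
Integrate over the torus minus a small disk around the puncture, using Riemann's bilinear relation. The right side gives $0$, because $(dw)^{\displaystyle\cdot}$ vanishes near the puncture and both factors have zero period on the imaginary cycle. The real and imaginary cycles have intersection number $\pm2$, so
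$$\pm\tfrac12(A\dot B-B\dot A)=\oint P\,g^{-1}dw,$$
where $P$ is a primitive of $\dot fg\,dw$ near the puncture. It is single-valued, since the puncture is the only singularity of $g\,dw$. Choose $P$ to vanish at $\operatorname{Re}w=-\infty$. Integration by parts gives $P/g=\dot c_1/w+O(w^{-2})$. Hence
$$A\dot B-B\dot A=\pm4\pi i\,\dot c_1,$$
which is nonzero by Proposition \ref{P2}. By \eqref{AB}, $\det(\mathbf I,\dot{\mathbf I})\ne0$.\qed

\subsection{Proof of Proposition \ref{P4}}
The Lam\'e function
$$\varphi(t,\nu)=\frac{\sigma(\nu+t)}{\sigma(\nu)\sigma(t)}\exp(-t\zeta(\nu))=\frac1t-\frac{\wp(\nu)}2\,t+O(t^2)$$
is doubly periodic in $\nu$ and satisfies $\varphi_{tt}=(2\wp(t)+\wp(\nu))\varphi$. Logarithmic differentiation gives $\varphi_\nu=\varphi_t+\zeta(t)\varphi+t\wp(\nu)\varphi$. Since $\varphi_\nu$ has mean zero, the means $K_Z$ and $K_X$ of $\varphi$ over the two periods solve
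$$\mathcal LK:=tK''+K'+(\zeta(t)-2t\wp(t))K=0.$$
Put $\mu(t)=2\zeta_1(t/2)-\zeta(t)$. The elliptic functions $\psi/\varphi$ and $\mu-\varphi_t/\varphi$ of $\nu$ have simple poles at $0$ and $-t$ only, and both equal $1/\nu+\mu+O(\nu)$. So $\psi=\mu\varphi-\varphi_t$, and $I=\mu K-K'$ for either period. We have $\mu'=\wp(t)-\wp_1(t/2)$, and the addition theorem gives $\mu^2=\wp(t)+2\wp_1(t/2)$. Together with $\mathcal LK=0$ this yields
\begin{equation}\label{ode}
I'+\Big(\mu+\frac1t\Big)I=\Big(\wp_1(t/2)-\frac2t\int_0^{t/2}\wp_1\Big)K .
\end{equation}
The coefficient of $I$ is regular at $0$. That of $K$ is positive, because $\wp_1$ is increasing.

Let $\theta=(E-e)\omega/2>0$, and put $K_*=(1-\theta)K_Z+\theta K_X$ and $I_*=(1-\theta)I_Z+\theta I_X$. Since $\psi(0,\nu)=\wp(\nu)-e$,
$$K_*=\frac1t-\frac e2\,t+O(t^2),\qquad I_*(0)=0.$$
The function $K_0=\sigma_1/\sigma=\sqrt{\wp-e}$ has the same expansion as $K_*$. It is positive on $(0,\omega)$ and satisfies $K_0''=(2\wp+e)K_0$, so there
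$$\mathcal LK_0=(et+\zeta_1(t))K_0<0.$$
The expression $t(K_*'K_0-K_*K_0')$ vanishes at $0$ and has derivative $-K_*\mathcal LK_0$. Hence $K_*/K_0$ increases as long as $K_*>0$, and so $K_*>0$ on $(0,\omega)$. By \eqref{ode}, $I_*>0$ there. Since $2p<\omega$,
\begin{equation}\label{pos}
(1-\theta)I_Z(2p)+\theta I_X(2p)>0.
\end{equation}
This excludes the direction $(0,-1)$.

As $\omega\to\omega_0$, we have $p\to0$, $\theta\to0$ and $I_X(2p)\to-2/\omega_0$. So \eqref{pos} gives $I_Z(2p)>0$. As $\omega\to\infty$, \eqref{theta} gives on the line $\operatorname{Re}\nu=\omega/2$
$$\psi(2p,-\nu)=C\big(1+e^{2p-2\nu}+O(\omega e^{-\omega})\big)^2,$$
where $C>0$ does not depend on $\nu$ and $|e^{2p-2\nu}|\le1$. The mean is $C(1+o(1))>0$.\qed

\section{Genus three}\label{S4}
Let $m\in\{1,2\}$ and $\gamma=2m-1$. We first describe $\cM_\gamma$ by finitely many equations.

Consider Riemann surfaces $\Sigma$ of genus $\gamma$ with a top and a bottom boundary arc, separated by two punctures, one of which is marked. We require that $G$ act on $\Sigma$ as it does on a piece with three $Y$-points. Then $\Sigma/G$ is a disk or a M\"obius band with three labelled boundary points and one interior point. It has no automorphisms, so these surfaces form a manifold of dimension $d=2$ for $\gamma=1$ and $d=5$ for $\gamma=3$.

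Given $\alpha\ne0$, let $z$ be the bounded harmonic function equal to $\pm|\alpha|$ on the two arcs. Orient $\Sigma$ so that $s\to+\infty$ at the marked end. Give each zero of $dw$ a sign, so that $\rho_X$ preserves the signs and $\rho_Z$ reverses them. Such a choice extends uniquely to nearby surfaces. So the triples $(\Sigma,\text{signs},\alpha)$ form a manifold $\mathcal W$ of dimension $d+1$.

Let $u$ be the $\rho_Z$-odd harmonic function with zero Neumann data such that $u=(\operatorname{sign}\alpha)s+O(1)$ at the ends, and $u=\mp k\log|\xi|+O(1)$ at a zero $\xi=0$ of order $k$ and sign $\pm$. Let $v$ be its conjugate, with $v=0$ on $X$ near the marked end. The period problem is:
\begin{enumerate}
\item[(a)] the periods of $dv$ lie in $2\pi\Z$,
\item[(b)] the form $dx$ in \eqref{weier} is exact.
\end{enumerate}
The forms $dv$, $dx_1$, $dx_2$ transform by the three nontrivial characters of $G$. So, near the set where (a) holds, their classes (reduced mod $2\pi$ for $dv$) form a continuous section $\Phi$ of the bundle with fiber $H^1(\Sigma,\R)/H^1(\Sigma,\R)^G$. This bundle has rank $d$. The class of $dx$ is defined only where (a) holds, and we extend it continuously. The choice of extension affects neither zeros nor degrees.

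The zeros of $\Phi$ are $G$-equivariant minimal immersions with the boundary and the ends of a piece. Among them, embeddedness is open because the helicoidal ends vary continuously, and closed by the maximum principle. Also $\tau$ is locally constant. Hence $\cM_\gamma$ is open and closed in $\Phi^{-1}(0)$.

If a hypersurface of $\mathcal W$ meets $\cM_\gamma$ in a compact set, the restriction of $\Phi$ has a mod $2$ degree along that set. If finitely many such hypersurfaces bound a compact part of $\cM_\gamma$, their degrees add up to $0$. Let $n_\gamma(\alpha)$ be the degree on a slice of constant $\alpha$.

\begin{proposition}\label{P5}
Let $M_n\in\cM_\gamma$ have bounded angles $\alpha_n$ and no subsequence converging in $\cM_\gamma$. Then, after passing to a subsequence, $\alpha_n\to m\pi/2$ and:
\begin{enumerate}
\item $M_n$ converges to a piece $M'$ of genus $m-1$ and angle $-m\pi/2$,
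\item near two points $x=\pm i^mr_n$, where $r_n\to\infty$, it converges to parts of vertical right-handed copies of $H$ (the {\em columns}),
\item far from $Z$ and from the columns, its normal tends to the vertical.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P6}
Let $\delta>0$. There is a subset of $\cM_\gamma\cap\{|\alpha-m\pi/2|<\delta\}$ that contains all but finitely many terms of every sequence satisfying (1)--(3). It is cut off from the rest of $\cM_\gamma$ by a hypersurface on which the degree is $1$ if $\gamma=1$, and $n_1(\pi)$ if $\gamma=3$.
\end{proposition}

\begin{proposition}\label{P7}
If $M_n\in\cM_3$ and $\alpha_n\to\infty$, a subsequence converges to a symmetric genus-three helicoid with three $Y$-points.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3}]
Fix $\alpha_1>m\pi/2+\delta$. By (K5), $\alpha>\pi/2$ on $\cM_\gamma$. By Propositions \ref{P5} and \ref{P6}, the slice $\alpha=\alpha_1$ and the hypersurface of Proposition \ref{P6} bound a compact part of $\cM_\gamma$. For $\gamma=1$ this gives $n_1(\pi)=1$. For $\gamma=3$ it then gives $n_3(\alpha_1)=1$ for all $\alpha_1>\pi$. This proves Theorem \ref{T3}, and Proposition \ref{P7} gives Theorem \ref{T2}.
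\end{proof}

\subsection{Proof of Proposition \ref{P5}}
We pass to subsequences freely. Let $\alpha_n\to\alpha$. The curvature is bounded by Lemma \ref{L5}. Let $r_n$ be the largest distance from $Z$ of a point $q_n\in M_n$ where $|N_3|\le1/2$. Beyond that distance, $M_n$ consists of its two ends, which are graphs over sectors of angle $2\alpha_n$.

Suppose that $r_n$ is bounded. The limit then has the same genus, number of $Y$-points and $\tau$ as $M_n$. Its ends are conformal half-strips on which $u$ has one sign and zero Neumann data. So $y$ has a limit there, and the angle of the sector shows that the limit is $1$. The flat structures $|dw|$ and the signs converge, so $M_n$ converges in $\cM_\gamma$. Hence $r_n\to\infty$.

Translate $\wtM_n$ horizontally so that $q_n$ stays bounded, and let $Q$ be the limit. It is not a union of horizontal planes, so it crosses every horizontal plane \cite{HM}. But $\wtM_n$ meets the planes $z=\pm\alpha_n$ only in $\partial M_n$. So $q_n$ stays at bounded distance from both boundary lines. These become parallel, $\alpha=j\pi/2$ for an integer $j$, and $Q$ has finite total curvature modulo a translation.

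Over the outer half-plane, away from the lines, $Q$ has $j$ sheets in the slab. So it is not flat, and by (K4) its ends are asymptotic to horizontal planes or vertical helicoids. Thus, far from $q_n$ and on either side of the lines, there are $j$ nearly horizontal sheets. The part of $Q$ in the slab is connected, since a component that misses one of the two lines would be planar. By Gauss--Bonnet its total curvature is $2\pi j+2\pi(1-\chi)$, where $\chi\le1$ is its Euler characteristic. We call it a cluster. The half-turn $\rho_Z$ gives a second one.

Move inward to the next point where $|N_3|\le1/2$ and repeat. The number of sheets is still $j$, and the process stops after finitely many clusters. So the limit $M'$ of $M_n$ has $j$ sheets and $|N_3|\ge1/2$ outside a large cylinder around $Z$.

Consider the curve of $M'$ on that cylinder that meets $X^+$. If it were closed, it would also meet $X^-$ by the symmetry $\rho_X$. It would then be $\rho_Z$-invariant, which is impossible because $\rho_Z$ reverses $N_3$. So it runs from the bottom line to the top line. This curve and its image under $\rho_Z$ leave no room for others. Hence $M'$ is a piece of angle $\pm\alpha$. Let $\gamma'$ be its genus. Comparing total curvatures,
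\begin{equation}\label{count}
\gamma-\gamma'\ge\sum_{\text{pairs of clusters}}(j+1-\chi).
\end{equation}

If $j$ is odd, the clusters are far from $X$, so $\tau(M')=\tau(M_n)$. By \eqref{count} and (K5), $M'$ is part of a helicoid. Thus $|\tau|=\pi/2$, which forces $\gamma=1$ and $j=1$. If $j$ is even, the clusters are far from $Y$, so $M'$ has three $Y$-points and $\gamma'\ge1$. This forces $\gamma=3$, $j=2$ and $\gamma'=1$.

In both cases $j=m$, there is one pair of clusters, and $\chi=1$. So the clusters are helicoids, with sheets at distance $\pi$. Any limit taken far from them and from $Z$ consists of entire graphs with $m$ sheets in the slab, hence of horizontal planes. This gives (3).

Finally, follow a sheet of $\wtM_n$ counterclockwise. The height changes by $\pm2\pi+o(1)$ around $M'$ or a column, and by $2\pi+o(1)$ around all three. The two columns have the same handedness. So they are right-handed and $M'$ is left-handed.\qed

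\subsection{Proof of Proposition \ref{P6}}\label{open}
{\em Coordinates.} We glue top to bottom by $\rho_X$, so that $z$ is defined mod $2\alpha$ and the ends are flat half-cylinders for the metric $|dw|$. The middle part will be a surface $\Sigma'$ of genus $m-1$, with signs. For $m=1$ it is a cylinder. For $m=2$ it ranges over a compact neighborhood $\mathcal U$, in the slice of angle $-\pi$, of the set of genus-one pieces of that angle. That set is compact by Proposition \ref{P5}, and we choose $\mathcal U$ to contain no other zeros.

Let $b_1=-1$ if $m=1$. If $m=2$, let $b_1=1$ and $b_2=-a$ with $a\in[\frac12,2]$. Let $S$ be the sphere punctured at $0$, $\infty$ and the $b_j$, with
$$dw=\frac\alpha\pi\Big(\frac2m\sum_{j=1}^m\frac{d\xi}{\xi-b_j}-\frac{d\xi}\xi\Big),\qquad\rho_X(\xi)=\bar\xi,$$
and $z=0$ for large real $\xi>0$. The $m$ zeros of $dw$ get the sign $+$, and $\infty$ is the marked end. Let $S^*$ be a conjugate copy of $S$, exchanged with it by $\rho_Z$.

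Scale $\Sigma'$ so that its ends have circumference $2\alpha$. Truncate the half-cylinders and glue them, matching $z$. The puncture $0$ of $S$ is joined to the end $s\to-\infty$ of $\Sigma'$ by a cylinder of length $L_0$. The puncture $b_1$ of $S$ is joined to the puncture $b_m$ of $S^*$ by a cylinder of length $L_1$. Complete the picture by $\rho_Z$. For $m=1$ the second cylinder has circumference $4\alpha$, and of the two gluings we take the one for which $\rho_Z$ has no fixed point on it.

Cutting along $z\equiv\alpha$ gives a point of $\mathcal W$. Each column is now a strip. For large lengths the $d+1$ parameters $(\Sigma',a,L_0,L_1,\alpha)$ can be read off from the flat structure, so they are coordinates by invariance of domain. (Omit $a$ if $m=1$.) We use the region
$$\mathcal B=\{\Sigma'\in\mathcal U,\ \tfrac12\le a\le2,\ |\alpha-m\pi/2|\le\delta,\ L_0\le L_1\le3L_0,\ L_0\ge L\},$$
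with $\delta$ small and $L$ large.

\medskip
{\em The function $u$.} Let $-k_0$ and $k_1$ be the means of $\partial u/\partial s$ on the cylinders of lengths $L_0$ and $L_1$. The residue theorem on $S$ gives
\begin{equation}\label{k1}
k_0+2k_1=1+m\pi/\alpha .
\end{equation}
Let $L_0,L_1\to\infty$. The form $df$ has imaginary periods. By the usual compactness for differentials on degenerating surfaces, $df/(1+|k_0|+|k_1|)$ subconverges on $\Sigma'$, $S$ and $S^*$ to forms with simple poles. As $u$ is odd, its values on compact parts of $S$, away from the vertical points, equal both $k_0L_0$ and $k_1L_1/2$ up to $O(1+|k_0|+|k_1|)$. With \eqref{k1}, this shows that $k_0$ and $k_1$ are bounded and
\begin{equation}\label{k2}
k_0L_0=k_1L_1/2+O(1).
\end{equation}
On each cylinder, $y$ differs from $-k_0$ or $k_1$ by an error that decays exponentially with the distance from the extremities. For $\alpha=m\pi/2$, we find that $k_1\to6/5$ if $L_1=L_0$, and $k_1\to6/7$ if $L_1=3L_0$. So $k_1-1$ has opposite signs on these two faces of $\mathcal B$.

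\medskip
{\em Periods.} Start at the origin and follow $X$ to the beginning of the cylinder that leads to $S$. Climb to the top line, follow it through $S$ to the middle of a column, and descend to height $0$. If $m=2$ we arrive on $X$, and we return along $X$ through $S^*$. If $m=1$ we arrive at a $Y$-point, and we return along the image of the path under $\rho_Y$. Call the loop $\lambda$. The $G$-orbit of $\lambda$ and the cycles of $\Sigma'$ generate $H_1(\Sigma,\Z)$.

The function $v$ is constant along the lines, except for jumps of $\pm\pi$ at the two vertical points of $\Sigma'$ when $m=2$. So, by \eqref{k1},
$$\int_\lambda dv\equiv-\frac{2\alpha}m(k_0+k_1)\equiv\frac{2\alpha}m(k_1-1)\pmod{2\pi}.$$
In $\mathcal B$ this vanishes only for $k_1=1$. In that case $k_0=m\pi/\alpha-1$. As $L_0\to\infty$, the periods on $\Sigma'$ then converge, up to positive factors, to the section $\Phi(\Sigma',\alpha-m\pi)$ of genus $m-1$. On $S$, the residues of $df$ show that for suitable $\Lambda\to\infty$,
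\begin{equation}\label{form}
\Lambda^{-1}g\,dw\to\xi^{m-1-\alpha/\pi}\prod_j(\xi-b_j)^{2\alpha/(m\pi)-1}\,d\xi .
\end{equation}
For $\alpha=m\pi/2$ this is $\xi^{m/2-1}d\xi$.

Let $\ell_j$ be the integral of the modulus of the limit form from $0$ to $b_j$. The two vertical parts of the path, and its part in $\Sigma'$, have bounded length. The top line has direction $e^{i\alpha}$. So, where (a) holds, $\Lambda^{-1}\int_\lambda dx$ converges to
$$F=-2\ell_1\cos\alpha\quad(m=1),\qquad F=-e^{i\alpha}\ell_1-\ell_2\quad(m=2).$$
For $m=2$, $\operatorname{Im}F$ changes sign at $\alpha=\pi$, and there $F=1-a$. In both cases $F$ has a single zero, at $\alpha=m\pi/2$ and $a=1$, and its degree is $\pm1$.

It follows that, for large $L$, $\Phi$ has no zero on the faces of $\mathcal B$ other than $L_0=L$. Choose the extensions in $\Phi$ close to the limits just found. On the slice $L_0=L$, replace by linear homotopies first the periods by their limits, and then $k_1-1$ by $2L-L_1$. No zero appears on the boundary, and we arrive at the map
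$$\big(2L-L_1,\ \Phi(\Sigma',\alpha-m\pi),\ F\big).$$
Its degree is $1$ for $m=1$. For $m=2$ it is the degree in genus one at angle $-\pi$, which is $n_1(\pi)$ by mirror symmetry.

\medskip
{\em The zeros in $\mathcal B$ belong to $\cM_\gamma$.} Take a sequence of zeros with $L_0\to\infty$. Then $\alpha\to m\pi/2$, $a\to1$, and the middle part subconverges to an embedded piece. By \eqref{form}, the map $(x/\Lambda,z)$ converges on the cut sphere $S$ to
$$\Big(\frac2m\,\xi^{m/2},\ \sum_j\arg(\xi-b_j)-\frac m2\arg\xi\Big),$$
and on $S^*$ to its image under $\rho_Z$. These are two graphs, and their heights differ by $\pi$ wherever they overlap. So two points with the same image must both lie in one column, or both in the ends, or both in $\Sigma'$ with its two cylinders.

Deep inside a cylinder, $v$ is almost constant along each level curve, which is therefore almost straight. In a column each level is one such arc. In the other two cases, two such arcs leave an embedded compact part in opposite directions. So the surface is embedded.

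For $m=2$, the middle part contributes $+\pi/2$ to $\tau$, by the mirror image of Lemma \ref{L1}. The ray $X^+$ then follows a whole ruling of a right-handed column, which contributes $\pi$. Thus $\tau=3\pi/2$.

\medskip
{\em Degenerating sequences enter $\mathcal B$.} Let $M_n$ satisfy (1)--(3). Then $\whM_n$ contains flat cylinders of diverging lengths along the ends of $M'$ and along the columns. Cut along them. Besides a part that converges to $M'$, there remain two parts exchanged by $\rho_Z$, each containing one end. Each has $m+2$ holes and Euler characteristic $-m$. Completing it by half-cylinders therefore gives a sphere, and the residues of $dw$ and the lines identify it with $S$ for some $a>0$. By (3), $x/r_n$ converges on it to a conformal map, so $a\to1$. By (1) and (2), $k_0,k_1\to1$, so $L_1/L_0\to2$ by \eqref{k2}. Hence $M_n\in\mathcal B$ for large $n$.\qed

\subsection{Proof of Proposition \ref{P7}}
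We claim that $|N_3|\ge1/2$ outside a fixed cylinder around $Z$. Otherwise, by Lemma \ref{L5} and (K3), translates of $\wtM_n$ converge to planes that are not horizontal. Then $y\to0$ on disks that span larger and larger intervals of heights. This contradicts Lemma \ref{L4}.

So a subsequence of $M_n$ converges to a nonflat surface that contains $X\cup Z$, has three $Y$-points, and has $\tau=3\pi/2$. By Lemma \ref{L5} it is a genus-$\gamma$ helicoid with vertical axis, and $\gamma\le3$. The involution $\rho_Y$ has four fixed points, including the puncture, so $\gamma$ is odd by Riemann--Hurwitz. By Lemma \ref{L1}, $\gamma\ne1$.\qed

\appendix
\section{Auxiliary results}
\subsection{The zero level in genus one}
\begin{lemma}\label{L1}
Let $M$ belong to $\cM_1$, or be a symmetric genus-one helicoid asymptotic to $H$. Then $X^+$ contains exactly one vertical point, the normal there equals the limit of the normal along $X^+$, and $\tau=-\pi/2$. Going up $Z$, the function $v-z$ changes by $-2\pi$.
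\end{lemma}
\begin{proof}
There are two vertical points, counted with multiplicity, and none lies on $Y$ or $Z$. So they are simple points $\pm V$ with $V\in X^+$. The level $z=0$ consists of $X$ and a Jordan curve that crosses $X$ orthogonally at $\pm V$.

As $t\downarrow0$, one half of the level $z=t$ converges to a path that runs from the origin to $V$, along half of the Jordan curve to $-V$, and out along $X^-$. Orient $M$ so that $s$ increases on this path. Then $u\to+\infty$ along $X^-$, and $u\to-\infty$ along $X^+$.

Let $\epsilon=\pm1$ be the sign of $u$ near $V$. There $f=-\frac\epsilon2\log(w-w(V))+O(1)$, so the path turns by $\epsilon\pi/2$ at $V$. Likewise it turns by $-\epsilon\pi/2$ at $-V$. The arc in between is embedded in a half-plane, so it turns by $\epsilon\pi$. Since $v-z$ is constant at infinity, $v$ increases along $Z\cap\{|z|\le T\}$ by
$$2T+2\epsilon\pi+o(1).$$
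Here $T=\alpha$, with no error term, or $T\to\infty$.

Apply the argument principle to $g$ on $\{u>0,\ |z|<T\}$, which contains one pole and one end. The function $v$ is monotone along the oriented boundary arcs where $u=0$. So its total variation on $\{u=0\}$ is $2T+2\pi+o(1)$. That set contains $Z$, and also arcs through the other two $Y$-points. Hence $\epsilon=-1$.

So $u$ goes from $0$ to $-\infty$ between the origin and $V$, whereas on $H$ it would go to $+\infty$. Beyond $V$ it goes from $-\infty$ back to $-\infty$. This gives $\tau=-\pi/2$.
\end{proof}

\subsection{Closed curves}
From now on all pieces belong to $\cM_1\cup\cM_3$.

\begin{lemma}\label{L2}
Let $C$ be a Jordan curve in the interior of $M\setminus(X\cup Z)$. Suppose that each element of $G$ either moves $C$ off itself or preserves each side of $C$. Then $C$, alone or with one of its images, bounds a compact domain in $M\setminus(X\cup Z)$.
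\end{lemma}
\begin{proof}
The image of $C$ in $M/G$ is simple and two-sided, so it bounds a disk or a M\"obius band $D$. If $D$ contains the branch point, the monodromy around $\partial D$ is $\rho_Y$, because squares in $G$ are trivial. The orbit of $C$ then has two elements. Otherwise each component of the preimage of $D$ has degree at most two, because $\pi_1(D)$ is cyclic.
\end{proof}

\begin{lemma}\label{L3}
Every regular level of $z$ is a single curve joining the two ends.
\end{lemma}
\begin{proof}
The value of $\tau$, or Lemma \ref{L1}, gives a vertical point on $X$, so $0$ is a critical value. Let $C$ be a closed component of a regular level. If $\rho_Z$ preserved $C$, it would preserve its direction and its upper side, hence the orientation of $M$. So $C$ has trivial stabilizer.

By Lemma \ref{L2} and the maximum principle, $C$ and $\rho_XC$ bound an annulus disjoint from $X$. The function $z$ has no critical point on it. Its zero level is then a Jordan curve symmetric about $X$, which must meet $X$. This is a contradiction.
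\end{proof}

\subsection{Embeddedness controls $y$}
Call a height {\em special} if $y$ has a zero or a pole on $\wtM$ at that height. There are at most $24$ special heights per period, and $0$ is one of them. The last step of the next proof is close to an argument in \cite{HPR}.

\begin{lemma}\label{L4}
Let $\Gamma_n$ be a level curve of $\wtM_n$ at distance $T_n$ from the special heights, and let $c_n=\sup_{\Gamma_n}|y|\ge1$. If $c_nT_n\to\infty$, then $y\to1$ uniformly on $\Gamma_n$.
\end{lemma}
\begin{proof}
We use Montel's theorem that zero-free holomorphic functions of bounded valence form a normal family. Put $\eta=y/c_n$. We may assume that its critical values on $\whM_n$, and its value at the ends, converge to a finite set. Add $0$ and $\infty$ to this set and call it $B$.

Suppose the lemma fails. By Lemma \ref{L3}, the sets $\eta(\Gamma_n)$ are connected, and their diameters do not tend to $0$. So there are $q_n\in\Gamma_n$ with $\eta(q_n)\to\eta_0\notin B$. Choose a simply connected domain $U\Subset\C\setminus B$ that contains $\eta_0$ and an imaginary point $\eta_1$. Continue the inverse of $\eta$ from $q_n$ over $U$.

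The function $R=df/d\eta$ has bounded degree, and no zero or pole over $U$. So $R/R(q_n)$ subconverges to a zero-free function. Montel's theorem for $y$, on the flat disk of radius $T_n$ about $q_n$, gives $|dy/dw|\le C|y|/T_n$ at $q_n$. Hence
$$R_n:=|R(q_n)|\ge c_nT_n/C\to\infty.$$
Therefore $\xi=(f-f(\eta_1))/R_n$ is a coordinate on a disk of fixed radius. In it $\eta$ converges to a univalent function, and $c_n\,dw=df/\eta$.

Suppose that $u(\eta_1)=o(R_n)$. Then $u$ vanishes at points $\xi_n\to0$. Since $\eta_1$ is imaginary, $c_n\wtM_n$ converges near these points to the universal cover of a catenoid. Consecutive sheets are disjoint, so that cover has a positive Jacobi field. This is impossible, because it is unstable.

Otherwise we may assume that $u\ge\epsilon R_n$ on a smaller disk. Integrate \eqref{weier} by parts from a point with $\xi<0$. On a still smaller disk this gives, for a constant $x_0$,
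$$2c_n(x-x_0)=e^f\eta^{-1}(1+o(1)),\qquad \frac{dx}{x-x_0}=df+o(|df|).$$
So each point $f$ has a partner $f+2\pi i+o(1)$ on the same vertical line, and the partner depends continuously on $f$. Their heights differ by $c_n^{-1}(2\pi\operatorname{Re}(1/\eta)+o(1))$. This changes sign near $\eta_1$, so $\wtM_n$ intersects itself, a contradiction.
\end{proof}

\subsection{Curvature estimate}
\begin{lemma}\label{L5}
The curvature is uniformly bounded on $\cM_1\cup\cM_3$. If $\alpha_n\to\infty$ and $\wtM_n-q_n$ converges to a nonflat surface, that surface is a genus-$\gamma$ helicoid with vertical axis, and $q_n$ stays at bounded distance from $Z$.
\end{lemma}
\begin{proof}
Suppose that $\lambda_n\ge1$, that $\lambda_n\alpha_n\to\infty$, and that $\lambda_n(\wtM_n-q_n)$ has bounded curvature and converges to a nonflat surface $Q$. We prove the conclusion of the second statement for $Q$, and also that $\lambda_n$ is bounded. The first statement follows by taking for $\lambda_n$ the maximum of the curvature.

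The surface $Q$ is a limit of at most two copies of $M_n$. So it has finite genus and finitely many vertical points, and it contains at most two limits of the lines of reflection.

Suppose that $Q$ has more than one end. By (K2), it has a planar or catenoidal end that contains no ray of those lines. Using the symmetries of $\wtM_n$, we may assume that this end comes from $M_n$. The elements of $G$ that survive in the limit fix a common point. A large sphere about that point cuts the end in a curve, which is a limit of curves $C_n$ as in Lemma \ref{L2}.

The domain given by that lemma lies in the convex hull of two balls of fixed radius, in the rescaled picture. So its limit contains no planar or catenoidal end. It therefore lies on the inner side of $C_n$, and $Q$ has exactly two ends, exchanged by an element of $G$. By \cite{S}, $Q$ is a catenoid. The axis of that element meets the waist orthogonally in two points. These can only come from the two $Y$-points off $Z$, whose midpoint is the origin. Then $Q$ contains a line, which is absurd.

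So $Q$ is a genus-$\gamma$ helicoid. Its axis is vertical, because it has only finitely many vertical points. At every large height it has a point near its axis where $u=0$ and $|y|$ is bounded below. By a diagonal argument we find such points of $\wtM_n$, with $|y|\ge c\lambda_n$, at distance $T_n$ from the special heights, where $\lambda_nT_n\to\infty$. By Lemma \ref{L4}, $y\to1$ on the level curves through them. Hence $\lambda_n$ is bounded. Moreover $u$ is strictly monotone on those curves, so it vanishes there only on $Z$. Thus $q_n$ stays at bounded distance from $Z$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} J. Bernstein, C. Breiner: Conformal structure of minimal surfaces with finite topology. Comment. Math. Helv. 86 (2011).
\bibitem{BBs} J. Bernstein, C. Breiner: Symmetry of embedded genus 1 helicoids. Duke Math. J. 159 (2011).
\bibitem{Bo} A. I. Bobenko: Helicoids with handles and Baker--Akhiezer spinors. Math. Z. 229 (1998).
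\bibitem{C} P. Collin: Topologie et courbure des surfaces minimales proprement plong\'ees de $\R^3$. Ann. of Math. 145 (1997).
\bibitem{CKMR} P. Collin, R. Kusner, W. H. Meeks III, H. Rosenberg: The topology, geometry and conformal structure of properly embedded minimal surfaces. J. Differential Geom. 67 (2004).
\bibitem{FM} L. Ferrer, F. Mart\'{\i}n: Minimal surfaces with helicoidal ends. Math. Z. 250 (2005).
\bibitem{F} D. Freese: Screw motion invariant minimal surfaces from gluing helicoids. arXiv:2111.03909.
\bibitem{HPR} L. Hauswirth, J. P\'erez, P. Romon: Embedded minimal ends of finite type. Trans. Amer. Math. Soc. 353 (2001).
\bibitem{HKW} D. Hoffman, H. Karcher, F. Wei: Adding handles to the helicoid. Bull. Amer. Math. Soc. 29 (1993).
\bibitem{HM} D. Hoffman, W. H. Meeks III: The strong halfspace theorem for minimal surfaces. Invent. Math. 101 (1990).
\bibitem{HTW} D. Hoffman, M. Traizet, B. White: Helicoidal minimal surfaces of prescribed genus. Acta Math. 216 (2016). Parts I and II: arXiv:1304.5861 and arXiv:1304.6180.
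\bibitem{HW08} D. Hoffman, B. White: Genus-one helicoids from a variational point of view. Comment. Math. Helv. 83 (2008).
\bibitem{HW09} D. Hoffman, B. White: The geometry of genus-one helicoids. Comment. Math. Helv. 84 (2009). Numbering as in arXiv:0707.2393.
\bibitem{MR93} W. H. Meeks III, H. Rosenberg: The geometry of periodic minimal surfaces. Comment. Math. Helv. 68 (1993).
\bibitem{MR05} W. H. Meeks III, H. Rosenberg: The uniqueness of the helicoid. Ann. of Math. 161 (2005).
\bibitem{P} J. P\'erez: Riemann bilinear relations on minimal surfaces. Math. Ann. 310 (1998).
\bibitem{S} R. Schoen: Uniqueness, symmetry, and embeddedness of minimal surfaces. J. Differential Geom. 18 (1983).
\bibitem{TW} M. Traizet, M. Weber: Hermite polynomials and helicoidal minimal surfaces. Invent. Math. 161 (2005).
\bibitem{WHW} M. Weber, D. Hoffman, M. Wolf: An embedded genus-one helicoid. Ann. of Math. 169 (2009).
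\end{thebibliography}
\end{document}
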